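# Decremental connectivity and component sums in triple-logarithmic time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the connected components of an arbitrary graph can be maintained under edge deletions in $(\log\log\log n)^{O(1)}$ expected amortized time per edge. Within the same bound, the data structure supports vertex weights from a commutative group, weight updates, and queries for the total weight of a component. It is a Monte Carlo data structure in the Word RAM model.

On general sparse graphs, the best previous bound was $O(\log n(\log\log n)^2)$, obtained from fully dynamic connectivity. Sublogarithmic bounds were known for special classes, such as forests and planar graphs, and for graphs of large average degree. Our result shows that deletion-only connectivity is easier than fully dynamic connectivity on all graphs, as conjectured by Łącki and Sankowski.

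## 1 Introduction

When edges may be both inserted and deleted, the amortized cost of connectivity is almost settled. Holm, de Lichtenberg and Thorup [HLT01] gave a deterministic $O(\log^2 n)$ bound, and Huang et al. [HHK+23] reached $O(\log n(\log\log n)^2)$ with randomization. Pătraşcu and Demaine [PD06] proved that $\Omega(\log n)$ is necessary. Recent work has concentrated on worst-case guarantees [MPY26]. With insertions only, the cost drops to inverse-Ackermann [Tar75].

The *decremental* problem, with deletions only, goes back to Even and Shiloach [ES81]. It is solvable in linear total time on forests [ASS97], planar graphs [ŁS17] and minor-free graphs [HR21]. For general graphs with $n$ vertices and $m$ edges, Aamand et al. [AKL+23] improved a bound of Thorup [Tho99] to $O(m+n\log^7 n)$. On general sparse graphs, however, nothing better than the fully dynamic bound was known. Łącki and Sankowski [ŁS17] conjectured that the logarithmic barrier can be broken for general graphs too.

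Berendsohn and Sokołowski [BS26] recently asked how fast one can also maintain the total weight of every component. For forests they obtained $O(\log^* n)$ amortized time, using a recursive decomposition into small clusters with few boundary vertices. An expander has no such decomposition. This leads to the question studied here: can connectivity and component sums be maintained in sublogarithmic time in *every* decremental graph?

**Setting.** We maintain a simple graph whose vertices have weights in a commutative group. The operations are:

- `delete(e)`: remove the edge $e$.
- `connected(u,v)`: report whether $u$ and $v$ lie in the same component.
- `update-weight(v,x)`: change the weight of $v$ to $x$.
- `component-sum(v)`: report the total weight of the component of $v$.

As in [BS26], weights are only added and subtracted. All other computation takes place on a Word RAM with words of $\Theta(\log n)$ bits.

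### 1.1 Results and techniques

**Theorem 1.1.** *For every constant $\gamma$, there is a randomized data structure that performs the initialization and any $q$ of these operations in expected total time*
$$(n+m+q)\,(\log\log\log n)^{O(1)}.$$
*With probability at least $1-n^{-\gamma}$, all its answers are correct.*

Correct answers are determined by the input, so the theorem also holds if operations depend on earlier answers.

**Shallow forests.** We represent the components by a pointer forest of triple-logarithmic depth, which undergoes a triple-logarithmic number of pointer changes per edge. Queries and sums are then immediate. The forest is built in *generations*. Each generation merges groups of vertices and passes only a fraction of its edges to the next one.

**Nearest anchors.** A generation attaches every group to its nearest *anchor*, which is a large or randomly chosen group. Groups far from all anchors are cut out in small balls with few boundary edges. The remaining edges induce a graph on the few anchors.

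Unfortunately, that graph is fully dynamic, because nearest anchors change. Our main structural step splits its edges into *levels* by length. An edge inserted at some level always joins anchors that lower levels connected just before (Lemma 4.2). Each level is therefore a decremental problem relative to the levels below. This is a dynamic counterpart of Mehlhorn's observation on Voronoi regions [Meh88].

**Two scales.** A level has few anchors and many edges, so we solve it by sampling. We first use anchors of density $1/\mathrm{poly}(\log\log n)$. The samples are then small enough to be handled by generations with anchors of density $1/\mathrm{poly}(\log n)$. The samples arising there are small enough for [HLT01].

**Finding crossing edges.** Sampling misses some edges between different groups, and these must be found. Scanning the smaller side of every split costs $\log n$ per edge. Instead, we give the edges short tags and keep parities of tags in packed words along the forest. The forest is stable enough that moving these words is cheap.

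Several ingredients are borrowed. We use distance labels [ES81], ball growing [Awe85], geometric priorities as in [MPX13], packed merging [AH97], and cancellation of internal edges [AGM12, KKM13]. Lemma 2.2 is a variant of known sampling lemmas [KKT95, Tho99, CGLS15]. The rounds in Section 3.2 are adapted from [AKL+23].

### 1.2 Outlook

We do not claim optimality. The bound of [BS26] remains better on forests, and that of [AKL+23] on graphs of large average degree. We have not optimized the exponent, and the result is purely asymptotic. It remains open whether $O(\log^* n)$ is possible on all graphs, and whether a deterministic data structure can be sublogarithmic.

## 2 Preliminaries

Let $U$ be the set of vertices and half-edges of the input graph. We call its members *elements*. Put $N=|U|$ and $L=\log N$, with binary logarithms. We assume that $N$ is large and ignore rounding. Throughout, **$\tilde O$ hides factors $(\log\log\log N)^{O(1)}$**. "With high probability" means with probability $1-N^{-\gamma'}$ for a sufficiently large constant $\gamma'$.

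We use four thresholds, where $C_0$ is the constant of Lemma 5.2:
$$s=(\log L)^{2C_0+1},\qquad Z=L^{50},\qquad Y=2^{L^{0.04}},\qquad B=2^{L^{0.05}}.$$

The operation sequence is fixed. Every procedure uses fresh random choices that never influence its own input, so we may condition on that input in its analysis.

**Splittings and streams.** Step $0$ is the initialization, and step $t\ge1$ is the $t$-th deletion. A *splitting* $\mathcal P$ is a sequence of partitions $\mathcal P_t$ of $U$, where $\mathcal P_{-1}=\{U\}$ and each partition refines the previous one. The *origin* of a part is the part that contained it one step earlier. The parts with a given origin are its *pieces*. A splitting has at most $2N$ distinct parts overall.

An *edge* has two ends in $U$ and is *alive* during an interval of steps. For an edge set $E$, the size $|E|$ and the maximum degree count all edges that are ever alive. An alive edge *crosses* $\mathcal P$ if its ends lie in different parts. Let $\operatorname{cr}(E,\mathcal P)$ be the number of edges of $E$ that ever do so.

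We write $\mathcal P\vee E$ for the sequence obtained by merging parts along alive edges. We call $E$ a *stream for $\mathcal P$* if every edge born at step $t$ has both ends in one part of $\mathcal P_{t-1}$. In that case $\mathcal P\vee E$ is a splitting. A stream remains a stream if some edges die earlier, or if $\mathcal P$ is replaced by a coarser splitting.

In the *initial* splitting, from step $0$ on, each vertex forms a part with its half-edges. The input edges form a stream of degree $1$ for it. Our task is to maintain their join.

**Forests and stages.** A splitting is *represented* by a rooted forest on the elements and some auxiliary nodes, with one tree per part. The initial splitting is represented by stars. Further forests are built in *stages*. A stage may give each part of the previous splitting a *target*, and the root of that part becomes a child of its target. A target is one of the following:

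- A *name*, which is an auxiliary root of this stage. The set of elements below a name only shrinks over time.
- An element whose own part has no target in this stage. Such a pointer is a *jump*.

A part is *retargeted* at a step if its target differs from that of its origin. Every stage keeps its own copy of its forest.

Certain retargetings will be declared *rare* in Section 2.1. Suppose that the path from an element $x$ to its root changes in some step. Then the first differing pointer results from a retargeting, or from the creation of the stars. Unless it results from a rare retargeting, we say that $x$ is *disturbed*. The *instability* $I$ of a forest is an upper bound on the number of steps in which any one element is disturbed.

We assume the following two properties, which are verified in Section 6.

- **(A1)** The number $T$ of stages and the depth $h$ of every forest are $\tilde O(1)$. Every forest has $\tilde O(N)$ pointer changes in expectation.
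- **(A2)** There are at most $N/L^{42}$ rare retargetings. Whenever Section 3 is applied to a forest and an edge set $H$, we have $I\cdot\mathbb E|H|\le NL^{1/5}$.

**Basic operations.** We apply the pointer changes of a step by first detaching and then attaching subtrees. Subtree sums in any commutative group can then be maintained in $O(h)$ time per change.

This gives us the sizes of parts. We can also attach items to elements and list the items of a part in $O(h)$ time each, by keeping lists of children with nonzero counts. By retaining the old pointers during a step, we can find the old and the new root of any element. Doing so for one element below each changed node reports all splits and all changes of roots. We use these operations without further comment.

### 2.1 Explicit components

The data structure of [HLT01] maintains a spanning forest of a $\beta$-vertex graph under edge insertions and deletions in $O(\log^2\beta)$ amortized time. Its Euler-tour trees find and weigh a component in $O(\log\beta)$ time, and list it in $O(\log\beta)$ time per vertex.

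**Lemma 2.1.** *Let $\mathcal P$ be represented, and let $F$ be an edge set within a union of parts with at most $\beta$ elements. Let $F_1,\dots,F_k\subseteq F$, possibly with shorter lives, be such that each $\mathcal P\vee F_j$ is a splitting. We can maintain all these splittings by assigning names to parts of $\mathcal P$, in time $\tilde O(N+k|F|\log^4\beta)$. The term $\tilde O(N)$ can be shared by disjoint instances.*

*Once the part of $x$ in $\mathcal P\vee F_j$ has at most $\mu$ elements, the name of $x$ changes $O(1+\log\mu)$ times.*

*Proof.* A part receives a *vertex* when it first contains an end of an edge. When such a part splits, its vertex passes to a largest piece. The ends in the other pieces are listed and moved to new vertices. Each end moves at most $\log\beta$ times.

The weight of a vertex is the size of its part, rounded up to a power of two. It changes at most $\log\beta$ times. For each $j$, run [HLT01] on the vertices and $F_j$, treating a move as a deletion and an insertion.

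After a step, examine the components containing an affected vertex. Each lies within one old component. Among those with the same old name, a heaviest one keeps it. All others receive new names, which we write to their vertices. Parts without a vertex have no name.

A renamed component has at most twice as many elements as the one keeping the name. It therefore has at most $2/3$ of the elements of the old component. An element that loses its name lies in a piece of at most half the size, and it gains a name at most once between two losses. Both bounds follow. ∎

**Token stages.** We often apply Lemma 2.1 with $\beta=N$, as follows. Choose a set $D$ of *tokens* by sampling elements with probability $L^2/Z$, possibly adding $N/L^{46}$ further elements. With high probability, $|D|\le N/L^{45}$, and every part with $\mu\ge Z$ elements has at least $\mu/Z$ tokens.

Add a loop at every token, so that the components can also count and list their tokens. Our edges will never join a token-free part to another part. Using the names of one splitting $\mathcal P\vee F_j$ as targets gives a *token stage*.

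A retargeting in a token stage is *rare* if the part contains a token and its origin lay in a part of $\mathcal P\vee F_j$ with more than $B$ elements. By Lemma 2.1, the stage has $O(|D|L)$ rare retargetings. Every element undergoes $O(\log B)$ other retargetings, since token-free parts have fewer than $Z\le B$ elements.

### 2.2 Sampling

**Lemma 2.2.** *Let $H$ be a stream for $\mathcal P$. Let $D\subseteq U$ meet both parts of every edge of $H$ while that edge crosses $\mathcal P$. Let $S$ contain each edge of $H$ independently with probability $p$. Let $\mathcal A$ be any splitting coarser than $\mathcal P$, possibly depending on $S$. Then, for every $\lambda\ge1$,*
$$\mathbb E\operatorname{cr}(H,\mathcal A)\le\frac2p\Big(\mathbb E\operatorname{cr}(S,\mathcal A)+|D|\log\lambda+\frac{2|H|}{\lambda}\Big).$$

*Proof.* For $F\subseteq H$, let $V(F)$ be the set of edges of $H$ that ever cross $\mathcal P\vee F$. Let $S^*$ consist of the edges of $S$ that never cross $\mathcal A$.

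Process $S^*$ by decreasing last step of life. Keep an edge if, at that step, it crosses the join of $\mathcal P$ with the edges kept so far. Unborn edges lie inside parts, so these joins only become coarser during the process. Each kept edge merges two classes that meet $D$. Thus the kept set $F$ has at most $|D|$ edges, and $V(F)\cap S^*=\emptyset$. Also, $\mathcal P\vee F$ refines $\mathcal A$. Hence
$$\operatorname{cr}(H,\mathcal A)\le|V(F)|,\qquad |V(F)\cap S|\le\operatorname{cr}(S,\mathcal A).$$

For any fixed $F$, we have $\mathbb E\,2^{-|V(F)\cap S|}=(1-p/2)^{|V(F)|}\le2^{-p|V(F)|/2}$. There are at most $\lambda^{|D|}(1+1/\lambda)^{|H|}$ sets $F$ of size at most $|D|$. Summing over them and applying Jensen's inequality gives
$$\mathbb E\max_F\big(p|V(F)|/2-|V(F)\cap S|\big)\le|D|\log\lambda+2|H|/\lambda.$$
Apply this to the kept set. ∎

## 3 Finding the crossing edges

In this section, we show how to extract the crossing edges of a stream without spending logarithmic time on the others.

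**Lemma 3.1.** *Let $\mathcal P$ be represented. Let $X$ be a stream-free name for the following output, and let $E$ be a stream for $\mathcal P$ of degree at most $Y$. One token stage represents a splitting $\mathcal P^+$ coarser than $\mathcal P$ and yields a stream $X\subseteq E$ for $\mathcal P^+$, such that*
$$\mathcal P^+\vee X=\mathcal P\vee E,\qquad |X|\le\operatorname{cr}(E,\mathcal P).$$
*Every edge of $E$ that crosses $\mathcal P^+$ is alive in $X$. The expected time is $\tilde O(N+|E|)$.*

The main tool is the following. Suppose that items carrying *tags* are attached to elements, each during an interval of steps. The *bag* of a node is the set of tags that occur an odd number of times below it.

**Lemma 3.2.** *Consider $M$ items with tags of $b\le L^{0.06}$ bits, where $I\cdot\mathbb EM=O(NL^{1/5})$. Suppose that either*

1. *there are at most $L^{41}$ possible tags, or*
2. *items are only attached within parts of at most $B$ elements.*

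*Then all bags can be maintained in expected time $\tilde O(N+M)$. A membership test takes $O(L)$ time. A bag with $\ell$ tags can be listed in sorted packed form, or added modulo two to another bag, in amortized time $O(1+\ell L^{-4/5})$.*

*Proof.* Pack $u=L/(10b)$ tags into a word. A table of size $o(N)$ lets us merge two sorted packed lists, cancelling equal tags, in constant time per word.

Store a bag as a sum of sorted runs. The *nominal size* of a run counts the tags merged into it, ignoring cancellations. A run has rank $0$ if its nominal size is at most $u$. It has rank $j$ if this size lies in $(2^{j-1}u,2^ju]$, with ranks capped at $b$. We keep at most one run per rank and merge runs of equal rank.

A merge at rank $0$ takes constant time. At higher ranks below $b$, a merge raises the rank. At rank $b$, the actual length is at most $2^b$, which is at most the nominal size of the arriving run. So each tag pays $O(b/u)=O(L^{-4/5})$. To list a bag, merge all its runs and reset the nominal size. To test membership, search every run.

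Detaching or attaching a node $v$ adds its bag to $O(h)$ other bags. Consider an item below $v$, before or after the step. The path of its element changes at $v$ or earlier. So either that element is disturbed, or it lies below a rarely retargeted descendant of $v$.

In case 2, the second alternative is impossible. Indeed, we attach new items only after the pointer changes, and a rare retargeting concerns elements that were in a part larger than $B$. In case 1, we bound the bag size by $L^{41}$ whenever the second alternative occurs.

Each node has at most $h$ ancestors. By (A2), the moved bags therefore have total size $\tilde O(MI+N)$, and the time bound follows. ∎

### 3.1 Small parts

An edge is *revealed* at the first step at which it crosses a given splitting and has an end in a *small* part. We need two notions of smallness.

**Lemma 3.3.** *Let $\mathcal P$ be represented. All streams below have degree at most $Y$.*

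*(a) Call a part small if it has fewer than $Y$ elements. We can report the revealed edges of a stream $H$ for $\mathcal P$ in expected time $\tilde O(N+|H|)$.*

*(b) Let $\mathcal A_1,\dots,\mathcal A_k$, with $k\le L^{0.1}$, be splittings maintained over $\mathcal P$ by Lemma 2.1 with tokens. Call a part small if it has fewer than $Y$ tokens. Let $H_j$ be a stream for $\mathcal A_j$ whose alive edges have their ends in parts of $\mathcal P$ with tokens. We can report the revealed edges of all $H_j$ in expected time $\tilde O(N+k\sum_j|H_j|)$.*

*Proof.* We treat (a) as the case $k=1$, $\mathcal A_1=\mathcal P$, with every element counted as a token. In (b), token-free parts contain no ends and are ignored. In both cases, a relevant small part has at most $ZY\le B$ elements.

When a small part $P$ of $\mathcal A_j$ appears whose origin was not small, list the edges of $H_j$ with an end in $P$. Report the crossing ones that have not yet been reported. Number the others in a table belonging to $P$, and attach the tag ($j$, number) to both ends. All later pieces of $P$ use this table, and edges born inside them receive the next numbers. At most $ZY^2$ numbers are needed. All $j$ share one system of bags, to which case 2 of Lemma 3.2 applies.

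When a small part splits, consider every piece except one with the most tokens. Add up the bags of its roots and retain the tags with first component $j$. These identify exactly the tagged edges that leave the piece. Report them and remove their items.

For each $j$, an end is listed once and lies in a considered piece at most $\log Y$ times. The packed work is thus $O(k\log Y\cdot L^{-4/5})=O(1)$ per end. There are $O(N)$ roots to visit in (a), and $O(k|D|L)$ in (b). ∎

### 3.2 Large parts

**Lemma 3.4.** *Let $\mathcal P$ be represented. Let $H$ be a stream whose edges cross $\mathcal P$ only between parts with at least $Y$ elements. One token stage represents $\mathcal P\vee H$, in expected time $\tilde O(N+|H|)$.*

*Proof.* Choose tokens. Every crossing edge then joins two parts with tokens. Give each edge a uniformly random color in $\{1,\dots,L^8\}$, and let $S_i$ be the set of edges of color $i$.

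**Rounds.** Put $\mathcal R_0=\mathcal P$ and $E_0=H$. For $i=1,\dots,L$, let
$$\mathcal R_i=\mathcal R_{i-1}\vee(S_i\cap E_{i-1}).$$
Suppose that a part $P$ of $\mathcal R_i$ appears with at least $2^{i-1}$ but fewer than $2^i$ tokens, and its origin had at least $2^i$. We then *probe* $P$, that is, we find all alive edges of $H$ that leave it. Obtain $E_i$ from $E_{i-1}$ by letting the edges found in round $i$ die when they are found. The sets probed in one round are pairwise disjoint.

We claim that *both parts of an edge of $E_i$ crossing $\mathcal R_i$ have at least $2^i$ tokens*. By induction, both have at least $2^{i-1}$. Suppose that one has fewer than $2^i$. Let $P$ be the first part containing it that had fewer than $2^i$ tokens. The other part cannot also lie in $P$, so the edge leaves $P$. As $H$ is a stream, the edge was alive when $P$ was probed. It was then removed, a contradiction.

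In particular, no edge of $E_L$ crosses $\mathcal R_L$. So $\mathcal P\vee H$ is the join of $\mathcal P$ with the sampled and the found edges.

Next, *with high probability, at most $k=L^{10}$ edges of $E_{i-1}$ leave a set probed in round $i$*. By the claim, such a set cannot contain two parts of $\mathcal R_{i-1}$ joined by an edge of $E_{i-1}$. It is therefore a single part of $\mathcal R_{i-1}$, and no edge of $S_i\cap E_{i-1}$ leaves it.

Now $\mathcal R_{i-1}$ and $E_{i-1}$ are determined by $S_1,\dots,S_{i-1}$. Given those samples, each leaving edge has color $i$ independently with probability at least $L^{-8}$. For a fixed part and step with more than $k$ leaving edges, the failure probability is at most $e^{-L^2}$. A union bound applies.

Thus at most $|D|kL$ edges are found, and $|H|/L^7$ are sampled in expectation. Lemma 2.1 maintains all $\mathcal R_i$ and the final join within the stated time.

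**Implementing a probe.** Put $y=L^{13}$ and $Q=L^{40}$. Give every edge a random tag in $\{1,\dots,Q\}$ and a random fingerprint of $\Theta(L)$ bits. Attach its two ends as leaves of the forest. Maintain bags, and also subtree sums of fingerprints modulo two.

We add one layer to this copy of the forest. Each node numbers its children in order of arrival. Every $y$ consecutive arrivals are placed below a common *group node*, which is *full* once all $y$ have arrived. This only doubles the depth. Call a node *heavy* if more than $y^2$ ends lie below it.

To probe a set $P$ containing $z$ ends, proceed as follows.

1. List the previously found edges with an end in $P$, and determine which of them leave $P$.
2. Add the bags of the roots in $P$, and cancel the tags of those leaving edges. What remains comes from the at most $k$ unknown leaving edges.
3. Visit the roots in $P$ and the children of heavy nodes. At each visited non-heavy node, test its bag for every remaining tag. If some test succeeds, inspect all ends below the node and collect the edges that leave $P$.
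4. Compare the fingerprints of the leaving edges now known with the sum of the fingerprints at the roots. If they differ, inspect all $z$ ends.

The probed sets are independent of the tags and fingerprints, as long as no probe has erred. So step 4 detects any omission with high probability.

An unknown leaving edge is missed only if its tag equals that of another such edge, or of another end below the same non-heavy node. Thus the full inspection has probability at most $k(k+y^2)/Q$. The expected number of successful tests in step 3 is at most $k+kz/Q$, and each costs $\tilde O(y^2)$.

There are $O(hz/y^2)$ heavy nodes. A group node has at most $y$ children. Any other node has at most one child that is not a full group node. So step 3 visits $O(hz/y)$ nodes, apart from roots and full group nodes. Each visit costs $O(kL)$.

Within one round, the probed sets contain at most $2|H|$ ends and $|D|$ roots in total. Each node is visited at most once per round, because the part to which it belongs only shrinks. By (A1), there are $\tilde O((N+|H|)/y)$ full group nodes in expectation. Summing over the $L$ rounds gives expected time
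$$\tilde O\Big((N+|H|)\frac{kL^2}{y}+|H|\frac{Lk(k+y^2)}{Q}+|D|L(Q+ky^2)\Big)=\tilde O(N+|H|).\qquad∎$$

*Proof of Lemma 3.1.* Apply Lemma 3.3(a). When an edge is revealed, it dies in $H$, a copy of $E$, and is born in $X$. Lemma 3.4 represents $\mathcal P^+=\mathcal P\vee H$. One step before an edge enters $X$, it was either unborn or alive in $H$. In both cases its ends were in one part of $\mathcal P^+$. So $X$ is a stream for $\mathcal P^+$, and the other claims are immediate. ∎

## 4 One generation

In this section, we reduce the task of joining a stream to a short sequence of such tasks on few parts.

The input is a represented splitting $\mathcal P$ and a stream $E$ of degree at most $\Delta$. We are also given a *scale* $\theta\in\{s,Z\}$ and a number $\varepsilon\le1/8$. Put
$$c=\lceil\log(\theta^2\Delta)\rceil+1,\quad r=\lceil c/\varepsilon\rceil+1,\quad W=(r+1)c,\quad \Gamma=(2\theta\Delta)^{r+2}.$$
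Then $\Gamma\le2^{2W}$. In all our applications, $W\le\sqrt\theta$.

### 4.1 Labels and pairs

*Mark* every element with probability $1/\theta$. A part of $\mathcal P$, and each of its elements, is *anchored* if one of the following holds:

- The part has at least $\theta$ elements.
- The part contains a mark of this generation, or of a previously started generation of scale at least $\theta$.

Otherwise the part is *free*. Pieces of a free part are free.

A *walk* alternates moves inside parts with alive edges. Its length is its number of edges. Let $d(x)$ be the distance from $x$ to an anchored element. For free $x$, a *candidate* is the anchored end of the last edge of a shortest such walk. An anchored element is its own only candidate.

Since $E$ is a stream, a walk at step $t$ gives a walk at step $t-1$ that is no longer. Hence balls only shrink and $d(x)$ never decreases. While $d(x)$ stays constant, the candidate set only shrinks.

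Give every element an independent priority $\kappa\in\{0,\dots,c-1\}$ with $\Pr[\kappa\le j]=2^{j+1-c}$. If $d(x)\le r$, let the *tie set* $A(x)$ consist of the candidates of least priority. The *label* of $x$ is
$$\lambda(x)=c\,d(x)+\kappa(a)\qquad(a\in A(x)).$$
Otherwise, put $\lambda(x)=\infty$. Finite labels are below $W$. Labels never decrease, and $A(x)$ only shrinks while $\lambda(x)$ is constant. For an alive edge $xy$ with finite labels, $|\lambda(x)-\lambda(y)|\le c$.

Such an edge has *level* $\lambda(x)+\lambda(y)<2W$. It gives rise to a *pair* $ab$ of that level for all $a\in A(x)$ and $b\in A(y)$. Pairs are edges between anchored elements. When the level of an edge changes, all its pairs die and new ones are born.

Call two edges of $E$ *adjacent* if they ever have ends in the same free part. An edge has at most $2\theta\Delta$ adjacent edges. So at most $\Gamma$ edges are *near* it, meaning within $r+1$ adjacency steps. In particular, every element has at most $\Gamma$ candidates, and the set of all pairs has degree at most $\Gamma^3$.

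Call $x$ *unlucky* if, at some step, a ball of radius at most $r$ around $x$ has at least $\theta^2$ elements and no mark of this generation. For each radius, it suffices to consider the last step at which the ball is that large. So $x$ is unlucky with probability at most $\eta=(r+1)e^{-\theta}$. Note that $\eta\Gamma^3\le1/\theta$.

**Lemma 4.1.** *In expectation, there are $O(|E|W^2)$ pairs, and all labels and pairs can be maintained in time $\tilde O(N+|E|W^{O(1)})$. The probability that the tie set of a given element ever has more than $3c$ members is at most $\varepsilon/4$.*

*Proof.* Fix the marks, an element $x$ and a distance $d$. Order the candidates at this distance by the step at which they drop out, latest first.

For $j\ge1$, the tie set at label $cd+j$ consists of candidates of priority $j$ that precede every candidate of smaller priority. Since $\Pr[\kappa=j]=\Pr[\kappa<j]$, it has at least $i$ members with probability at most $2^{-i}$.

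Now let $j=0$. If $x$ is not unlucky, it has at most $\theta^2\Delta$ candidates. The number with priority $0$ is then binomial with mean at most $1$. It is at least $i$ with probability at most $2^{1-i}$.

So the largest tie set at each label has second moment $O(1+\eta\Gamma^2)=O(1)$. The Cauchy–Schwarz inequality, summed over both labels, bounds the number of pairs. The last claim follows from $W2^{-3c}+\eta\le\varepsilon/4$.

To maintain the labels, each end $y$ with $d(y)<r$ *offers* the values $(\lambda(y)+c,a)$, for $a\in A(y)$, to the part at the other end. A free part keeps its offers in a search tree with multiplicities. Its least offers determine its label and tie set.

In each step, first list the ends in newly free parts. Also move the ends in all but a largest piece of each free part that split. An end is handled $O(\log\theta)$ times in this way. Then settle the distances in increasing order, revisiting only parts that split or whose offers changed. A part that has lost distance $d$ withdraws its offers and is reconsidered at distance $d+1$. This is correct because offers for distance $d$ come only from distance $d-1$.

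The offers of an end change $O(W)$ times in expectation, and each change or move costs $\tilde O(W^{O(1)})$. ∎

### 4.2 Lower levels cover new pairs

**Lemma 4.2.** *Let $t\ge1$.*

*(a) Suppose that a pair $ab$ of level $\rho$ of the edge $e=xy$ is born at step $t$. Form a walk from $a$ to $b$ from $e$ and shortest walks from $x$ to $a$ and from $y$ to $b$. Every edge of this walk that was alive at step $t-1$ had level less than $\rho$ at that step.*

*(b) Consider a walk at step $t$ from an anchored element $a$ to an element $x$, with all labels finite. Let $\mathcal Q$ be coarser than $\mathcal P$. Suppose that at step $t-1$, no pair of an edge of the walk crossed $\mathcal Q$. Then $A_{t-1}(x)$ lies in the part of $\mathcal Q_{t-1}$ containing $a$.*

*Proof.* (a) Suppose that $e$ was alive at step $t-1$. Tie sets do not grow at a fixed label, so one of its labels has increased. Hence its level was less than $\rho$.

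Along the shortest walk from $x$ to $a$, the label drops by exactly $c$ at each edge. Its edges therefore have level at most $2\lambda_t(x)-c\le\rho$, and levels never decrease. An old level equal to $\rho$ is possible only for the first edge. It requires
$$\lambda_{t-1}(x)=\lambda_t(x)=\lambda_t(y)+c,$$
with $x$ free at both steps.

If $e$ was alive at step $t-1$, this gives $\lambda_{t-1}(y)\ge\lambda_t(y)$. Then neither label of $e$ changed, a contradiction. If $e$ was unborn, then $y$ was in the free part of $x$. So $\lambda_{t-1}(y)>\lambda_t(y)$, again a contradiction. The other side is symmetric.

(b) Use induction along the walk, starting from $A_{t-1}(a)=\{a\}$. A move inside a part, or along an edge unborn at step $t-1$, stays in one part of $\mathcal P_{t-1}$. If this part was free, the old tie set is unchanged. If it was anchored, both old tie sets lie in it. For any other edge, its old pairs join every member of one old tie set to every member of the other. ∎

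### 4.3 Attaching and pruning

Put $\mathcal Q_{-1}=\mathcal P$, and process the levels $\rho=0,\dots,2W-1$ in order. A pair of level $\rho$ is *accepted* if, one step before its birth, its ends were in one part of $\mathcal Q_{\rho-1}$. The accepted pairs form a stream $H_\rho$ for $\mathcal Q_{\rho-1}$.

A *level solver*, given in Section 5, returns a splitting $\mathcal Q_\rho$ between $\mathcal Q_{\rho-1}$ and $\mathcal Q_{\rho-1}\vee H_\rho$. It represents the last splitting $\mathcal Q=\mathcal Q_{2W-1}$. Note that free parts of $\mathcal P$ remain parts of $\mathcal Q$. Put
$$\chi=\sum_\rho\operatorname{cr}(H_\rho,\mathcal Q_\rho).$$

**Lemma 4.3.** *One further stage represents a splitting $\mathcal P'$ between $\mathcal P$ and $\mathcal P\vee E$ with*
$$\mathbb E\operatorname{cr}(E,\mathcal P')\le2\varepsilon|E|+\Gamma^{2W}\,\mathbb E\chi.$$
*Its jumps lead from free parts to their candidates. Every element is retargeted $O(cW)$ times. Apart from the solver, the expected time is $\tilde O(N+|E|W^{O(1)})$.*

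*Proof.* We *prune* some free parts by placing them permanently into disjoint *blocks*. Pruning does not affect labels or pairs.

Every unpruned free part jumps to a member of its tie set. It keeps the target of its origin for as long as that target stays in the tie set. Here the old target of a newly free part is understood to be any of its own elements.

In each step, we prune according to two rules.

1. A part with a finite label becomes a block if its tie set exceeds $3c$ members. It also becomes a block if its new and old targets were in different parts of $\mathcal Q$ one step earlier.
2. While an unpruned part has label $\infty$, grow a ball around it among the unpruned parts. Stop as soon as the number of edges to other unpruned parts is at most $\varepsilon$ times the number of edges inside. Stop at radius $r$ in any case. The ball becomes a block.

All parts in such a ball are free, and it has at most $\Gamma$ elements. The search takes time proportional to the number of edges touched, up to a factor $\tilde O(1)$.

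Inside a block, we join parts along all edges except those that crossed $\mathcal P'$ just before the block was created. We do so by Lemma 2.1, treating the block as a single part before its creation, and use the resulting names as targets.

*The result is a splitting.* Suppose that two unpruned elements lie in one part of $\mathcal P'$, and regard anchored elements as their own targets. Their targets share a part of $\mathcal Q$. By rule 1, so did their old targets. In a new block, we only use edges that did not cross one step earlier. In an old block, we are joining a stream. So $\mathcal P'$ only refines. It is finer than $\mathcal P\vee E$, because all pairs and jumps are witnessed by walks.

*Retargetings.* Before it is pruned, an element has at most $W$ labels, with at most $3c$ targets for each. Afterwards, it is retargeted $O(\log\Gamma)=O(W)$ times.

*Crossing edges.* Call an edge *$\rho$-bad* if one of its pairs of some level $\rho'\le\rho$ is not accepted or ever crosses $\mathcal Q_{\rho'}$. Call it *bad* if this holds for some $\rho$. Let $b_\rho$ count the $\rho$-bad edges.

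By Lemma 4.2, an edge with an unaccepted pair of level $\rho$ is near a $(\rho-1)$-bad edge. Hence
$$b_\rho\le\Gamma b_{\rho-1}+\operatorname{cr}(H_\rho,\mathcal Q_\rho).$$
So at most $\Gamma^{2W}\chi$ edges are near a bad edge.

These edges include every edge that crosses while both its ends are unpruned, since the targets of its ends form one of its pairs. By Lemma 4.2(b), they also include all edges at a part pruned because of its targets.

Any other crossing edge leaves a block at the moment of its creation and leads to an unpruned part. Large tie sets account for at most $\varepsilon|E|/2$ such edges in expectation, by Lemma 4.1. Balls that meet the stopping condition account for at most $\varepsilon|E|$, since their interiors are disjoint.

A ball that never meets the condition contains at least $(1+\varepsilon)^{r-1}\ge2^c$ edges. It therefore has at least $\theta^2$ elements, and its center contains an unlucky end. Such balls account for at most $2|E|\eta\Gamma\le\varepsilon|E|/2$ edges in expectation. ∎

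From now on, a generation ends by applying Lemma 3.1 to $\mathcal P'$ and $E$. It thus outputs a represented splitting $\mathcal P^+$ and a stream $X\subseteq E$ with $\mathcal P^+\vee X=\mathcal P\vee E$. The size of $X$ is bounded by Lemma 4.3.

## 5 Solving the levels

We now give the level solver, and then apply it at both scales.

Let $H=H_\rho$. Suppose that we have a *joiner* for small streams. Given a splitting and a stream $F$, it returns a splitting between the given one and its join with $F$. In expectation, at most $\delta$ edges of $F$ ever cross the result. The solver has a parameter $p$ and works as follows.

1. Sample $H$ with probability $p$. Apply the joiner to $\mathcal Q_{\rho-1}$ and this sample, obtaining $\mathcal A$.
2. Apply Lemma 3.3 to $\mathcal A$ and $H$. Let $H'$ be $H$ with every edge dying when it is revealed.
3. Sample $H'$ afresh with probability $p$. Apply the joiner to $\mathcal A$ and this sample, obtaining $\mathcal B$.
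4. Let $R$ consist of the revealed edges whose ends were in one part of $\mathcal B$ one step before they were revealed. They are born in $R$ when revealed, so $R$ is a stream for $\mathcal B$. Apply the joiner to $\mathcal B$ and $R$, obtaining $\mathcal Q_\rho$.

**Lemma 5.1.** *We have*
$$\mathbb E|R|\le\frac2p\Big(\delta+\tilde O\Big(\frac{N\log\theta}{\theta}\Big)+\frac{2\,\mathbb E|H|}{\theta}\Big),$$
$$\mathbb E\operatorname{cr}(H,\mathcal Q_\rho)\le\delta+\frac2p\Big(\delta+\frac{NL+2\,\mathbb E|H|}{Y}\Big).$$

*Proof.* Take all marks that count for this generation, and one element from each minimal part of $\mathcal P$ with at least $\theta$ elements. This set meets every anchored part and has expected size $\tilde O(N/\theta)$. Since $|R|\le\operatorname{cr}(H,\mathcal A)$, Lemma 2.2 with $\lambda=\theta$ gives the first bound.

An edge that crosses $\mathcal Q_\rho$ either crossed $\mathcal B$ while alive in $H'$, or crosses $\mathcal Q_\rho$ as an edge of $R$. The second kind contributes at most $\delta$.

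Edges of $H'$ cross $\mathcal A$ only between parts that are not small. Choose one element from each minimal such part; there are at most $N/Y$ of them. Lemma 2.2 with $\lambda=Y$ now bounds the first kind. ∎

### 5.1 The high scale

**Lemma 5.2.** *There is an absolute constant $C_0$ with the following property. Let $E$ have degree at most $L$, let $L^{-0.01}\le\varepsilon\le1/8$, and suppose that $(\varepsilon^{-1}\log L)^{C_0}\,\mathbb E|E|\le N$. A generation of scale $Z$ takes three stages and expected time $\tilde O(N)$. It satisfies*
$$\mathbb E|X|\le2\varepsilon\,\mathbb E|E|+N/L^6.$$

*Proof.* Here $c=O(\log L)$ and $W=O(\varepsilon^{-1}\log^2L)\le L^{0.01+o(1)}$. Choose $C_0$ large enough that every term $|E|W^{O(1)}$ in this proof and in Section 4 has expectation $O(N)$. The pairs have degree at most $\Gamma^3\le Y$.

Choose tokens, including all marks of scale $Z$ drawn so far. Every anchored part then contains a token. Put $p=L^{-8}$, and let the joiner compute exact joins, so that $\delta=0$.

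Each of the $6W$ splittings of the solver is the join of $\mathcal P$ with some sampled edges and some edges of the sets $R$. By Lemma 5.1, there are $O(N/L^8)$ such edges in expectation. Lemma 2.1 maintains all these splittings in time $\tilde O(N)$, and Lemma 3.3(b) implements step 2 for all levels together. Only the last splitting is turned into a stage. Lemmas 4.3 and 3.1 supply the other two stages.

Finally, Lemma 5.1 gives $\mathbb E\chi\le NL^{10}/Y$. We also have $\Gamma^{2W}\le2^{4W^2}\le2^{L^{0.03}}$. Thus $\Gamma^{2W}\,\mathbb E\chi\le N/L^6$. ∎

### 5.2 The low scale

**Lemma 5.3.** *Let $E$ have degree $1$. A generation of scale $s$ with $\varepsilon=1/8$ takes $\tilde O(1)$ stages and expected time $\tilde O(N)$. It satisfies*
$$\mathbb E|X|\le\mathbb E|E|/4+N/s.$$

*Proof.* Here $W=O(\log^2s)=\tilde O(1)$. There are $\tilde O(N)$ pairs in expectation, and they have degree at most $\Gamma^3\le L$. Put $p=s^{-1/2}$.

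The joiner runs $3W^2$ generations of scale $Z$ with $\varepsilon=1/8$, each on the output of the previous one. An edge that crosses the result belongs to the last output stream. So Lemma 5.2 gives
$$\delta\le2^{-6W^2}N+2N/L^6,$$
provided that its size hypothesis holds.

The two samples have expected size $\tilde O(N/\sqrt s)$. By Lemma 5.1 and the bound on $\delta$ for the first call, so does $R$. Since $\sqrt s=(\log L)^{C_0+1/2}$, the hypothesis holds in all three calls.

All splittings of the solver are represented, so Lemma 3.3(a) implements step 2. There are $O(W^3)$ stages in total. As $2^{4W^2}=L^{o(1)}$, Lemma 5.1 gives
$$\Gamma^{2W}\,\mathbb E\chi\le2^{4W^2}\cdot O(W\sqrt s)\cdot\big(2^{-6W^2}N+N/L^6\big)\le N/s.\qquad∎$$

## 6 Proof of Theorem 1.1

We start with the initial splitting and the input edges, and run three phases. Each generation receives the output of the previous one.

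1. Run $\log s$ generations of scale $s$. By Lemma 5.3, the remaining stream has expected size at most $\sigma_0N$, where $\sigma_0=2/s$.
2. For $i=0,1,\dots$, while $\sigma_i>L^{-5}$, run a generation of scale $Z$ with
$$\varepsilon_i=\max\{\sigma_i^{1/(2C_0)},\,L^{-0.01}\},\qquad\sigma_{i+1}=3\varepsilon_i\sigma_i.$$
The hypothesis of Lemma 5.2 holds because $\sigma_i^{1/2}(\log L)^{C_0}\le1$. The next stream has expected size at most $\sigma_{i+1}N$.
3. Join the last stream, of expected size at most $N/L^5$, by Lemma 2.1. Use its names in a final stage.

In phase 2, $\log(1/\sigma_i)$ grows by a constant factor until $\varepsilon_i=L^{-0.01}$. After that, a constant number of generations remain. So the phase has $O(\log\log L)$ generations, and $T=\tilde O(1)$.

The final forest represents the connected components, and the expected total time is $\tilde O(N)$. It remains to verify (A1) and (A2).

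**Depth.** Consider a free part in a generation of scale $\theta$. We claim that its tree contains no jump of scale at least $\theta$.

Suppose that such a jump was made by an earlier generation. Its target lies in a part that was anchored for that generation. Any coarser part is then anchored for the present one. Otherwise, the jump was made inside the present level solver. Its target is then an end of an alive pair, and so is anchored as well. This proves the claim.

A tree without jumps has depth at most $T+1$. So a stage of scale $s$ increases the depth of any tree by $O(T)$, while a stage using only names increases it by at most one. Trees without jumps of scale $Z$ therefore have depth $O(T^2)$. Consequently, a stage of scale $Z$ increases the depth by $O(T^2)$. Thus $h=O(T^3)=\tilde O(1)$.

**Pointer changes.** A stage given by Lemma 2.1 has $O(N+|F|L^2)$ retargetings.

In the stage of Lemma 4.3, parts containing an alive end have $O(cW|E|)$ retargetings in total. Any other part is retargeted only when it is created or loses its last edge. So every stage has $\tilde O(N)$ retargetings in expectation.

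If a part has a different root than its origin, this is caused by a retargeting in its stage or by such a change of root in the previous stage. A pointer added by a stage changes only because of a retargeting or a change of root in the previous stage. Summing over the $T$ stages proves (A1).

**Instability.** There are $O(TL\cdot N/L^{45})\le N/L^{42}$ rare retargetings. A token stage increases the instability by $O(\log B)=O(L^{0.05})$.

Now consider the stage of Lemma 4.3. The new path of an element consists of its previous path, the pointer to its target, and possibly the previous path of that target. An element has $O(cW)$ targets over time. So this stage multiplies $I+1$ by
$$O(cW)\le(\log L)^{O(1)}/\varepsilon.$$

Since $(\log L)^{O(T)}=L^{o(1)}$, we have $I\le L^{0.05+o(1)}$ throughout phase 1. All edge sets there have expected size $\tilde O(N)$.

In generation $i$ of phase 2,
$$I\le\frac{L^{0.05+o(1)}}{\varepsilon_0\cdots\varepsilon_i},\qquad\sigma_i\le3^i\,\varepsilon_0\cdots\varepsilon_{i-1}.$$
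Its edge sets have expected size $O(\sigma_iNW^2)$. The product of this size and $I$ is at most
$$NL^{0.05+o(1)}\,W^2/\varepsilon_i\le NL^{1/5}.$$
This proves (A2).

**Operations and errors.** To answer `connected`, compare two roots. For the weights, give the half-edges weight zero and maintain subtree sums in the final forest. This costs $O(h)$ time and group operations per pointer change, `update-weight` or `component-sum`.

The only events that we assumed to hold with high probability concern token samples, the bound $k$ in Lemma 3.4, and fingerprints. There are polynomially many of them. A union bound gives error probability at most $n^{-\gamma}$.

To make the cost of a failed run negligible, cap every root search at $h$ pointers. If the work on deletions ever exceeds $N^2$, switch to a deterministic data structure such as [HLT01]. Since $N=n+2m\le n^2$, Theorem 1.1 follows. ∎
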